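\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Cutoff in boundary driven exclusion processes]{Cutoff and Gaussian
profile for boundary driven exclusion processes with nonlinear diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35, 82C22, 60J27}
\keywords{Stationary nonequilibrium states, cutoff, hydrodynamic
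fluctuations, boundary driven systems}

\begin{abstract}
For gradient speed change exclusion processes in dimension $d\le3$, placed
between two reservoirs of arbitrary densities in $(0,1)$, we compute the
limit of the total variation distance to the stationary state. The distance
falls from $1$ to $0$ at time $(d/2\gamma)N^2\log N$, in a window of order
$N^2$, along a Gaussian profile built from Spohn's long range covariance.
\end{abstract}

\maketitle

\section{Introduction}

A lattice gas in contact with two reservoirs of different densities settles
in a stationary state which carries a current and which, as a rule, cannot
be written down. Spohn \cite{Sp} predicted from fluctuating hydrodynamics
that the density fluctuations in this state are Gaussian, with long range
correlations. Landim, Milan\'es and Olla \cite{LMO} proved this for the
symmetric simple exclusion process. They followed the fluctuation field out
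of equilibrium, letting first the size $N$ and then the time go to infinity.

We show that fluctuating hydrodynamics also governs the approach of the
\emph{whole microscopic configuration} to the stationary state, and that it
does so for models with a nonlinear hydrodynamic equation
$\partial_t\rho=\Delta\Phi(\rho)$.

The prediction is easy to state. Let $\bar\rho$ be the stationary profile,
$D=\Phi'$ and $\chi(\rho)=\rho(1-\rho)$. At large times the fluctuation
field should solve
\begin{equation}\label{spde}
\partial_tY=\Delta\big(D(\bar\rho)Y\big)
+\nabla\cdot\big(\sqrt{2\chi(\bar\rho)D(\bar\rho)}\,W\big),
\end{equation}
where $W$ is a white noise. If $\gamma$ is the lowest decay rate of this
equation, a macroscopic initial condition leaves a trace of size
$N^{d/2}e^{-\gamma t}$ in $Y$. The trace disappears in the noise at time
$t_N=(d/2\gamma)\log N$. We prove that near this time the total variation
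distance to the stationary state converges to the distance between the two
corresponding Gaussian fields. No other observable remembers the initial
condition.

Sharp results of this kind are known when the exchange rates do not depend on
the configuration. Lacoin \cite{La} treated the segment and the circle, and
the recent papers \cite{Ch,HKS} treat higher dimensional tori. With
reservoirs, cutoff was studied in \cite{GNS}. It was proved for reversible
networks in \cite{Sa} and for unequal reservoirs on the segment in \cite{Tr}.
The profile for equal reservoirs on the segment is in \cite{GJMM}. These
works use features of the simple exclusion process, such as closed moment
equations, monotonicity or negative dependence. Our models have none of these
in general. They are not reversible, and their stationary state is unknown.
We know of no earlier proof of cutoff for such a conservative system.

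For gradient models with nonlinear diffusion, the law of large numbers with
reservoirs is in \cite{ELS,FLM}. Nonequilibrium fluctuations without
reservoirs were obtained by Chang and Yau \cite{CY} for one-dimensional
Ginzburg--Landau models, and by Landim and Sethuraman \cite{LS} for gradient
exclusion in $d\le3$. Jara and Menezes \cite{JM} treated the weakly
asymmetric process in $d\le 3$. These theorems concern weak convergence of the
density field, on bounded time intervals, from well prepared initial states.

The proof has two parts. We first follow the density field up to time $t_N$,
from arbitrary initial states. Here we use the flow estimate of \cite{JM}, a
two-scale logarithmic Sobolev inequality in the spirit of \cite{GOVW}, and
the pathwise entropy of \cite{Se}. This brings the entropy with respect to a
product measure down to the level of its production rate. That level is of
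order $N$ in $d=3$, which is far too large to control total variation.

The second part removes this obstruction. We compare the resolvent of the
process in $L^2$ with that of a system of free bosons. Comparisons of this
type go back to \cite{LaY}; ours is a duality argument like that of Aubin and
Nitsche. A Nash iteration then shows that the density of the process is close
in $L^1$ to a function of finitely many modes of $Y$.

\section{Notation and results}

Let $d\le3$, $\Lambda_N=\{1,\dots,N-1\}\times\bb T_N^{d-1}$ and
$\Omega=(0,1)\times\bb T^{d-1}$. For $1\le i\le d$, let $c_i$ be a strictly
positive local function on $\{0,1\}^{\bb Z^d}$ which depends neither on
$\eta(0)$ nor on $\eta(e_i)$. We assume the gradient condition: for some
local functions $h_i$,
\begin{equation}\label{grad}
c_i(\eta)\,[\eta(0)-\eta(e_i)]=h_i-\tau_{e_i}h_i\;.
\end{equation}
We also assume that the mean $D(\rho)$ of $c_i$ under the Bernoulli measure
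of density $\rho$ does not depend on $i$. Let $\Phi'=D$. Averaging
\eqref{grad} under a slowly varying product measure shows that the mean of
$h_i$ is $\Phi(\rho)$, up to a constant. An example is
$c_i=1+a[\eta(-e_i)+\eta(2e_i)]$, $a>-1/2$, for which $D(\rho)=1+2a\rho$.

Fix $0<\alpha,\beta<1$. We identify local functions with multilinear
polynomials, and we extend $\eta\in\{0,1\}^{\Lambda_N}$ by $\eta(x)=\alpha$
for $x_1\le0$ and $\eta(x)=\beta$ for $x_1\ge N$. This amounts to averaging
over independent Bernoulli variables in the reservoirs. A \emph{bond} is a
pair $b=(x,y)$, $y=x+e_i$, with at least one end in $\Lambda_N$. Its rate is
$c_b=\tau_xc_i$. The generator is
\[
L_Nf=\sum_{b=(x,y)}c_b\,\big\{\eta(x)[1-\eta(y)]+\eta(y)[1-\eta(x)]\big\}
\{f(\sigma^b\eta)-f(\eta)\}\;.
\]
Here $\sigma^b$ exchanges $\eta(x)$ and $\eta(y)$ if both ends lie in
$\Lambda_N$, and otherwise flips the end which lies in $\Lambda_N$. For
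$c_i=1$ this is the model of \cite{LMO}. Let $P_t$ be the semigroup of
$\mc L=N^2L_N$, and $\mu^N_{ss}$ its stationary state.

\medskip\noindent{\bf Macroscopic picture.} A sequence of probability
measures $\mu^N$ is \emph{associated to} a measurable $\rho_0:\Omega\to[0,1]$
if the empirical measure $N^{-d}\sum_x\eta(x)\delta_{x/N}$ converges to
$\rho_0(u)\,du$ in probability. Let $\rho_t$ solve
\begin{equation}\label{pde}
\partial_t\rho=\Delta\Phi(\rho)\;,\qquad \rho|_{u_1=0}=\alpha\;,\qquad
\rho|_{u_1=1}=\beta\;,
\end{equation}
with initial condition $\rho_0$. The stationary solution $\bar\rho$ is given
by $\Phi(\bar\rho)=(1-u_1)\Phi(\alpha)+u_1\Phi(\beta)$.

The operator $-D(\bar\rho)\Delta$ with Dirichlet conditions is self-adjoint
in $L^2(du/D(\bar\rho))$. Let $\varphi_1,\varphi_2,\dots$ be an orthonormal
basis of eigenfunctions, with $\varphi_1>0$ and eigenvalues
$\gamma=\gamma_1<\gamma_2\le\cdots$. The \emph{amplitude} of $\rho_0$ is
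\[
\mc A(\rho_0)=\lim_{t\to\infty}e^{\gamma t}
\int_\Omega(\rho_t-\bar\rho)\,\varphi_1\,du\;.
\]
The limit exists by Lemma \ref{hydro} below.

With $T_t=e^{tD(\bar\rho)\Delta}$, the stationary covariance of \eqref{spde}
is
\[
\mc C(G,H)=2\int_0^\infty\!dt\int_\Omega\chi(\bar\rho)D(\bar\rho)\,
\nabla T_tG\cdot\nabla T_tH\,du\;.
\]
This is Spohn's covariance, and for $D=1$ it is the one found in \cite{LMO}.
Set
\[
\sigma^2=\inf\big\{\mc C(G,G):\;
G\in\varphi_1+\mathrm{span}(\varphi_2,\varphi_3,\dots)\big\}\;.
\]
Since $2\int_0^\infty\!\int|\nabla T_tG|^2=\int G^2/D(\bar\rho)$, we have
$\sigma>0$. Recall that $t_N=(d/2\gamma)\log N$.

\begin{theorem}\label{main}
Let $\mu^N$ be associated to $\rho_0$. For every $s\in\bb R$,
\[
\lim_{N\to\infty}\big\|\mu^NP_{t_N+s}-\mu^N_{ss}\big\|_{TV}
=\erf\Big(\frac{|\mc A(\rho_0)|\,e^{-\gamma s}}{\sqrt8\,\sigma}\Big)\;.
\]
\end{theorem}

\begin{corollary}\label{cutoff}
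The number $\mc A_*=\max\{\mc A(1),-\mc A(0)\}$ is positive. For
$0<\ve<1$, the total variation mixing time of $L_N$ from the worst initial
configuration is
\[
t_{\rm mix}(\ve)=\frac{N^2}{\gamma}\Big\{\frac d2\log N
+\log\frac{\mc A_*}{\sqrt8\,\sigma\,\erf^{-1}(\ve)}+o(1)\Big\}\;.
\]
\end{corollary}

The proof also describes the stationary state in total variation. Let $\nu$
be the product measure defined at the beginning of Section \ref{s3}. Its
densities are $\rho_x=\bar\rho(x/N)+O(1/N)$. Put
\[
Z_j=N^{-d/2}\sum_{x\in\Lambda_N}\varphi_j(x/N)\,[\eta(x)-\rho_x]\;,\qquad
Z^J=(Z_1,\dots,Z_J)\;.
\]
Let $\mf n_J$ and $\mf s_J$ be the centered Gaussian laws on $\bb R^J$ with
covariances $\int\chi(\bar\rho)\varphi_j\varphi_k$ and
$\mc C(\varphi_j,\varphi_k)$ respectively.

\begin{theorem}\label{ness}
Under $\mu^N_{ss}$, the vector $Z^J$ converges in law to $\mf s_J$. Moreover,
\[
\lim_{J\to\infty}\limsup_{M\to\infty}\limsup_{N\to\infty}
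\Big\|\frac{d\mu^N_{ss}}{d\nu}
-M\wedge\frac{d\mf s_J}{d\mf n_J}(Z^J)\Big\|_{L^1(\nu)}=0\;.
\]
\end{theorem}

\begin{remark}
No smallness of $\beta-\alpha$ or of the nonlinearity is required, and
$\mu^N$ may be a Dirac mass. The gradient condition and the restriction
$d\le3$ are used in both parts of the proof. We do not treat non-gradient
rates or $d\ge4$.
\end{remark}

The three results are proved in Section \ref{s4}. They rely on Propositions
\ref{static} and \ref{res}, whose proofs occupy Sections \ref{s5} and
\ref{s6}. Throughout, $N$ is large and constants do not depend on $N$.

\section{Nonequilibrium fluctuations}\label{s3}

\noindent{\bf The reference measure.} Let $j_b=c_b[\eta(x)-\eta(y)]$ be the
current, and write $h_{i,x}=\tau_xh_i$. We choose densities $\rho_x$ which
depend only on $x_1$ and equal $\alpha$, $\beta$ in the reservoirs. We
require that, under the corresponding product measure $\nu$, the mean current
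$\nu(c_b)(\rho_x-\rho_y)$ be the same on all bonds parallel to $e_1$.

Such a profile exists by Brouwer's theorem, applied to the map which sends
$\rho$ to the harmonic function for the conductances $\nu(c_b)$. These
conductances are bounded above and below, so the first differences of $\rho$
are $O(N^{-1})$. Hence $\nu(c_b)=D(\rho_x)+O(N^{-1})$. It follows that the
second differences in $\Lambda_N$ are $O(N^{-2})$ and that
$\rho_x=\bar\rho(x/N)+O(N^{-1})$. By construction $\nu(\mc L\eta(x))=0$.

Write $\chi_x=\chi(\rho_x)$, $\omega_x=\eta(x)-\rho_x$,
$\xi_x=\omega_x/\chi_x$ and $\omega_A=\prod_{x\in A}\omega_x$. Let
$\partial_x$ be the derivative of a multilinear polynomial in $\eta(x)$.
Outside $\Lambda_N$ we have $\omega_x=0$, and we set $\partial_x=0$. Then
$\nu(\xi_xF)=\nu(\partial_xF)$. The function
\[
\nabla_bF=\partial_yF-\partial_xF-[\eta(x)-\eta(y)]\,\partial_x\partial_yF
\]
does not depend on $\eta(x)$, $\eta(y)$. It is the difference of the values
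of $F$ at the two configurations related by $\sigma^b$, and
$\mc L=N^2\sum_bj_b\nabla_b$.

Norms and adjoints refer to $L^2(\nu)$. Put
$\mc D(u)=N^2\sum_b\|\nabla_bu\|^2$ and $V=\mc L^*1$. Computing $\mc Lu^2$
gives, for some $c_0>0$,
\begin{equation}\label{energy}
\nu(u\,\mc Lu)\le\tfrac12\,\nu(Vu^2)-c_0\,\mc D(u)\;.
\end{equation}

We call \emph{remainder} a sum $\mc V=\sum_AG_A\omega_A$ with the following
properties. The sets $A\subset\Lambda_N$ are nonempty and have bounded
diameter. The coefficients are bounded. Finally $G_{\{x\}}=O(N^{-1})$, unless
$x$ is within bounded distance of the boundary.

\begin{lemma}\label{alg}
The function $V$ is a remainder which contains only sets with $|A|\ge2$. For
each $j$, $\mc LZ_j=-\gamma_jZ_j+N^{-d/2}\mc V_j$, where $\mc V_j$ is a
remainder.
\end{lemma}

\begin{proof}
Inside a reservoir the left side of \eqref{grad} vanishes. Therefore
$h_{1,x}$ is constant on each of the planes $x_1=0$, $x_1=N$. For $G$
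vanishing on these planes, a summation by parts and $\nu(\mc L\eta(x))=0$
give
\begin{equation}\label{lin}
\mc L\sum_xG(x)\,\omega_x=\sum_i\sum_{x\in\Lambda_N}(\Delta_{N,i}G)(x)\,
\{h_{i,x}-\nu(h_{i,x})\}\;.
\end{equation}
Here $\Delta_{N,i}$ is $N^2$ times the second difference in direction $i$,
and we write $\Delta_N=\sum_i\Delta_{N,i}$. Expand $h_{i,x}$ in the
$\omega_A$. Away from the boundary its linear coefficients add up to
$D(\rho_x)+O(N^{-1})$. This proves the second assertion.

The adjoint of $N^2j_b\nabla_b$, applied to $1$, is
\begin{equation}\label{Vb}
V_b=N^2(\rho_x-\rho_y)\,c_b\,
\{\xi_y-\xi_x-(\rho_x-\rho_y)\xi_x\xi_y\}\;.
\end{equation}
Up to a bounded local function, $V_b$ equals
$-N^2(\rho_x-\rho_y)\chi_x^{-1}j_b$. The coefficient of $j_b$ has bounded
increments. A summation by parts thus writes $V=\sum_bV_b$ as a constant plus
a sum of bounded local functions. Finally $\nu(V)=0$ and
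$\nu(V\omega_x)=\nu(\mc L\eta(x))=0$.
\end{proof}

For a probability measure $\mu=f\nu$, let $H(\mu)=\nu(f\log f)$ and
$I(\mu)=\mc D(\sqrt f)$. Let $\mf g=N$, $\log N$, $1$ in dimension $1$, $2$,
$3$ respectively, and let
\[
\Theta=N^{d-2}\mf g+(\log N)^2\;.
\]
Note that $\Theta=o(N^{d/2})$.

\begin{proposition}\label{static}
The following bounds hold for all probability measures $\mu$.
\begin{itemize}
\item[(a)] $H(\mu)\le CI(\mu)$.
\item[(b)] For each remainder, $\mu(\mc V)^2\le CI(\mu)\{H(\mu)+\Theta\}$.
\item[(c)] For each $\delta>0$ there are $J$, $K$ such that
$H(\mu)\le\delta I(\mu)+K\mu(1+|Z^J|^2)$.
\end{itemize}
\end{proposition}

By (b) and (c), for each $\delta>0$ there are $J$, $K$ such that
\begin{equation}\label{two}
H(\mu)+|\mu(V)|\le\delta I(\mu)+K\,\mu(|Z^J|^2+\Theta)\;.
\end{equation}
Let $J_0$, $K_0$ correspond to $\delta=c_0$. By \eqref{energy}, the $L^2$
norm of the solution of the Feynman--Kac equation does not increase in the
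following situation. If $\mu(W_r)\le(c_0/2)I(\mu)$ for all $\mu$ and $r$,
then for every $t\ge 0$
\begin{equation}\label{FK}
\bb E_\nu\exp\int_0^t
\big\{W_r-K_0|Z^{J_0}|^2-K_0\Theta\big\}(\eta_r)\,dr\;\le\;1\;.
\end{equation}

\begin{lemma}\label{hydro}
If $\mu^N$ is associated to $\rho_0$, the empirical measure at time $t$
converges in probability to $\rho_t\,du$, uniformly on compact time
intervals. For $\gamma'<\gamma$ we have
$\|\rho_t-\bar\rho\|_\infty\le Ce^{-\gamma't}$, uniformly in $\rho_0$. The
amplitude exists and is nondecreasing in $\rho_0$, and
$\mc A(0)<0<\mc A(1)$. The sequence $\mu^N_{ss}$ is associated to $\bar\rho$.
\end{lemma}

\begin{proof}
The first statement is proved as in \cite[Chapter 5]{KL}, \cite{ELS,FLM}. For
$\mu_t=\mu^NP_t$ we have
$\partial_tH(\mu_t)\le\mu_t(V)-2c_0I(\mu_t)$, so that
$\int_0^TI(\mu_t)\,dt\le C_TN^d$. An exchange modifies $\nu$ by a factor
$1+O(N^{-1})$. Hence the same bound holds for the bulk Dirichlet form with
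respect to the uniform measure, and the one and two blocks estimates apply.
By \eqref{lin}, limit points satisfy
\[
\partial_t\int\rho\,G=\int[\Phi(\rho)-\Phi(\bar\rho)]\,\Delta G
\]
for smooth $G$ vanishing at the boundary. The $H^{-1}$ distance between two
bounded solutions does not increase, which gives uniqueness. The solution is
classical for $t>0$ and obeys the comparison principle \cite{Va}.

The function $w=\Phi(\rho)-\Phi(\bar\rho)$ solves
$\partial_tw=D(\rho)\Delta w$. Comparison with $Ce^{-ct}\cos(u_1-1/2)$ shows
that $w\to0$ uniformly. For large times we then compare with
$Ce^{-\gamma't}\psi(u_1)$, where $\psi$ is the principal eigenfunction on a
slightly larger interval. This gives the stated rate.

For $m(t)=\int(\rho_t-\bar\rho)\varphi_1$ we get
\[
|m'+\gamma m|\le C\int(\rho_t-\bar\rho)^2\varphi_1\;.
\]
Taking $\gamma'>\gamma/2$, we see that $\mc A$ exists. If $\rho_0=0$ or
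$\rho_0=1$, then $\rho_t-\bar\rho$ has a sign and the right side is at most
$Ce^{-\gamma't}|m|$. Thus $\mc A\ne0$.

Every sequence of configurations has a subsequence associated to some
profile. The empirical measure at a large fixed time is therefore close to
$\bar\rho$, uniformly in the initial configuration. The last assertion
follows.
\end{proof}

\noindent{\bf Pathwise estimates.} Let $f_t$ be the density of $\mu^NP_t$ with
respect to $\nu$, and put
\[
\ell_t=\log f_t(\eta_t)\;,\qquad
a_t=\max\{\ell_t,\Theta\}^{1/2}\le CN^{d/2}\;.
\]
We write w.o.p.\ (with overwhelming probability) when the exceptional event
has probability at most $Ce^{-c(\log N)^2}$, uniformly in $t\ge1$ and in
$\mu^N$.

Let $\Psi$ be a functional of the path with $\bb E_\nu e^\Psi\le1$. By the
Markov property,
$\bb E_{\mu^N}\exp\{\Psi(\eta_{t+\cdot})-\ell_t\}\le1$. Hence
\begin{equation}\label{transfer}
\Psi(\eta_{t+\cdot})\le2a_t^2\qquad\text{w.o.p.}
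\end{equation}
For instance, Hoeffding's inequality gives $|Z_j(t)|\le C_ja_t$ w.o.p.

By Lemma \ref{alg},
\begin{equation}\label{sde}
dZ_j=-\gamma_jZ_j\,dt+N^{-d/2}\mc V_j\,dt+dM_j\;.
\end{equation}
The martingale $M_j$ has jumps of size $O(N^{-1-d/2})$ at total rate
$O(N^{d+2})$. By the exponential martingale inequality, its oscillation over
a unit time interval is at most $\log N$ w.o.p.

\begin{lemma}\label{path}
Let $q=e^{-\gamma}$. There are $J_1$, $K_1$ such that, w.o.p., for all
$0\le r\le1$,
\begin{gather}
\Big|\int_t^{t+r}e^{-\gamma_j(t+r-r')}\,\mc V_j(\eta_{r'})\,dr'\Big|
\le C_j\,a_t^2\;,\label{p1}\\
|Z^{J_1}(t+r)|\le q^r|Z^{J_1}(t)|+C(N^{-d/2}a_t^2+\log N)\;,\label{p2}\\
a_{t+1}\le\frac q4\,a_t
+K_1\Big(\sup_{[t,t+1]}|Z^{J_1}|+\sqrt\Theta\Big)\;.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
By Proposition \ref{static}(a),(b), $|\mu(\mc V_j)|\le C_j\{I(\mu)+\Theta\}$.
Apply \eqref{FK} and \eqref{transfer} to small multiples of $\pm\mc V_j$, for
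$r$ in a grid of mesh $N^{-2d}$. This bounds the left side of \eqref{p1}, for
all $r$, by
\[
C_j\Big(a_t^2+\int_t^{t+r}|Z^{J_0}|^2\Big)\;.
\]
Insert this bound in \eqref{sde}. Since $N^{-d/2}|Z^{J_0}|\le C$, Gronwall's
lemma gives $\sup_{[t,t+1]}|Z^{J_0}|\le Ca_t$. This proves \eqref{p1}, and
\eqref{p2} follows for any fixed $J_1$.

Since $\nu(\mc LF-VF)=0$ for all $F$, the measure $\nu$ is invariant for the
Feynman--Kac semigroup with potential $-V$. Therefore
\[
\bb E_{\mu^N}\exp\Big\{\ell_{t+1}-\ell_{t+r}
-\int_r^1V(\eta_{t+r'})\,dr'\Big\}\le1\;.
\]
Averaging over $r$ with Jensen's inequality, we find that w.o.p.
\[
\ell_{t+1}\le\int_0^1\{\ell_{t+r}+rV(\eta_{t+r})\}\,dr+\Theta\;.
\]
For every $\mu$ we have $\mu(\log f_{t+r})\le H(\mu)$. By \eqref{two}, we may
thus apply \eqref{FK} to
\[
W_r=\frac{c_0}{2\delta}\big\{\log f_{t+r}+rV-K(|Z^J|^2+\Theta)\big\}\;.
\]
By \eqref{transfer}, the last integral is w.o.p.\ at most
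\[
\frac{4\delta}{c_0}\,a_t^2
+K'\Big(\sup_{[t,t+1]}|Z^{J\vee J_0}|^2+\Theta\Big)\;.
\]
Choosing $\delta$ small gives \eqref{p3}.
\end{proof}

\begin{proposition}\label{clt}
Let $\mu^N$ be associated to $\rho_0$. Fix $\gamma'<\gamma$, $J\ge1$ and
$s\in\bb R$.
\begin{itemize}
\item[(a)] The probability that
$a_t\le C(N^{d/2}e^{-\gamma't}+\sqrt\Theta)$ tends to $1$, uniformly over
$t\in[t_N/2,2t_N]$.
\item[(b)] The variables
$\sup_{t_N/2\le t\le t_N+s}e^{-2\gamma(t_N-t)}|Z^J(t)|$ are tight.
\item[(c)] If $s_N\to s$, then $Z^J(t_N+s_N)$ converges in law to $\mf s_J$
translated by $(\mc A(\rho_0)e^{-\gamma s},0,\dots,0)$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $\gamma'>\gamma/2$. Fix a large $T$. By Lemma \ref{hydro} and
\eqref{p3}, with probability tending to one,
$|Z^{J_1}(T)|+a_T\le CN^{d/2}e^{-\gamma'T}$, where $C$ does not depend on
$T$.

Define $\kappa>0$ by $q+\kappa K_1=e^{-\gamma'}$, and let
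$m_t=|Z^{J_1}(t)|+\kappa a_t$. As long as $N^{-d/2}m_t$ is below a suitable
constant, \eqref{p2} and \eqref{p3} give
$m_{t+1}\le e^{-\gamma'}m_t+C\sqrt\Theta$. By induction, with probability
tending to one,
\begin{equation}\label{decay}
a_n\le C(N^{d/2}e^{-\gamma'n}+\sqrt\Theta)
\qquad\text{for all }n\in T+\bb N,\ n\le2t_N\;.
\end{equation}
This holds uniformly for $T$ in a unit interval, which proves (a).

By \eqref{sde}, \eqref{p1} and \eqref{decay}, for $T\le t\le2t_N$,
\[
Z_j(t)=e^{-\gamma_j(t-T)}Z_j(T)+\int_T^te^{-\gamma_j(t-r)}\,dM_j(r)+R_j(t)\;,
\]
where
\[
|R_j(t)|\le C_jN^{d/2}\sum_{n\in T+\bb N,\;n\le t}
e^{-\gamma_j(t-n)-2\gamma'n}+C_jN^{-d/2}\Theta\;.
\]
The first term of this bound is at most
$C_je^{\gamma(t_N-t)}e^{-(2\gamma'-\gamma)T}$, and the second tends to $0$.
By Doob's inequality, the supremum of the stochastic integral over a unit
interval has bounded mean. Summing over unit intervals gives (b).

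Now take $t=t_N+s_N$. By Lemma \ref{hydro}, the first term in the formula for
$Z_j(t)$ tends to $0$ if $j\ge2$. If $j=1$ it tends to
$e^{-\gamma s}e^{\gamma T}\int(\rho_T-\bar\rho)\varphi_1$.

The density of $\<M_j,M_k\>$ is a spatial average of bounded local functions.
Its $\nu$-mean tends to
$2\int\chi(\bar\rho)D(\bar\rho)\nabla\varphi_j\cdot\nabla\varphi_k$. By
\eqref{transfer} and the bounded differences inequality, at time $r$ it is
w.o.p.\ within $CN^{-d/2}a_r$ of that mean. By (a) and the martingale central
limit theorem, the vector of stochastic integrals converges to $\mf s_J$.
Letting $T\to\infty$ proves (c).
\end{proof}

\section{Convergence in total variation}\label{s4}

Put $n_1=N^{(d-2)_++0.01}$, so that $\Theta=o(n_1)$. In this section
functions depend on $(t,\eta)$, and norms refer to $dt\otimes\nu$ unless a
time is indicated. Given $J$, $K$ and $\lambda$, let
\[
U=K|Z^J|^2\;,\qquad \mc R=\lambda\,(\lambda+\partial_t+U-\mc L^*)^{-1}\;.
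\]
If $g$ is the density of a pair $(t,\eta_t)$, then $\mc Rg$ is its density
after an independent exponential time of rate $\lambda$, with killing at rate
$U$. For a polynomial $G$, let $|G|$ be the Euclidean norm of its
coefficients.

\begin{proposition}\label{res}
There is a constant $C_0$ with the following property. Fix $\ve>0$, then $J$
large enough, then $K$ large enough, and then $\lambda_0$ large enough. Let
$N$ be large, $\lambda_0\le\lambda\le n_1$ and $g\in L^2$.
\begin{itemize}
\item[(a)] There is $w$ such that $\|\mc Rg-w\|\le\ve\|g\|$,
$\|w\|\le\|g\|$, $\|\partial_tw\|\le\lambda\|g\|$ and
\[
\int\{\mc D(w_t)+\nu(Uw_t^2)\}\,dt\le C_0\lambda\|g\|^2\;.
\]
\item[(b)] If $\lambda$ is fixed, there are $J'$, $C'$ independent of $N$ and
$g$, and polynomials $G_t$ of degree at most $J'$, such that
\[
\|\mc Rg-G_t(Z^{J'})\|\le2\ve\|g\|\;,\qquad
\int|G_t|^2dt\le C'\|g\|^2\;.
\]
\end{itemize}
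\end{proposition}

We deduce that the law of the process near time $t_N$ is described by
finitely many modes.

\begin{proposition}\label{reg}
Let $\mu^N$ be associated to a profile, and fix $s\in\bb R$ and $\ve>0$.
There are $J'$, $C'$ with the following property. For large $N$ one can find
$s_N\in[s-\ve,s]$ and a polynomial $G_N$, of degree at most $J'$ and with
$|G_N|\le C'$, such that
\[
\|f_{t_N+s_N}-G_N(Z^{J'})\|_{L^1(\nu)}\le\ve\;.
\]
\end{proposition}

\begin{proof}
It suffices to prove this for small $\ve$, with $|s_N-s|\le4\ve$ and with an
error bounded by an absolute multiple of $\ve$. Let $t^*=t_N+s$,
$R=2000\gamma$ and $k_1=\lceil N^{(d-2)_++0.005}\rceil$.

\smallskip\noindent\emph{Step 1: a Nash inequality.} We claim that there are
$J$, $K$, $k_0$ such that, for $k_0<k\le k_1$, $\lambda=Rk$ and $g\ge0$,
\begin{equation}\label{nash}
\|g\|_1\le1\;,\quad\|g\|^2\le e^k\qquad\Longrightarrow\qquad
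\|2\mc Rg\|^2\le e^{k-1}\;.
\end{equation}
Let $v=\mc Rg$ and $A=\{v>e^{k/2}\}$. Since $\|v\|_1\le1$, the set $A$ has
measure at most $e^{-k/2}$, and $\|v1_{A^c}\|^2\le e^{k/2}$.

Take $w$ from Proposition \ref{res}(a), with accuracy $1/10$. The times at
which the section $A_t$ has $\nu(A_t)>e^{-k/4}$ form a set of measure at most
$e^{-k/4}$. On this set we use
$\|w_t\|^2\le2\|w\|\,\|\partial_tw\|\le2\lambda e^k$. At the other times the
entropy inequality gives
\[
\nu(w_t^21_{A_t})\le\frac4k\,\big\{\Ent(w_t^2)+\|w_t\|^2\big\}\;.
\]
Let $J_\delta$, $K_\delta$ be the constants of Proposition \ref{static}(c),
and take $J\ge J_\delta$, $K\ge K_\delta/\delta$. Then
\[
e^{-k}\|w1_A\|^2\le2Rk\,e^{-k/4}+4C_0R\,\delta+4(K_\delta+1)/k\;.
\]
For $\delta$ small and then $k_0$ large, this is at most $1/100$. Therefore
$\|v\|^2\le e^{k/2}+e^k/25$, which gives \eqref{nash}. We are free to
increase $k_0$.

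\smallskip\noindent\emph{Step 2: iteration.} We introduce random times
independent of the process. Let $T_{k_1}$ be uniform on the interval of
length $\ve$ centered at $t^*-\sum_{k_0<k\le k_1}(2Rk)^{-1}$. Let the
increments $T_{k-1}-T_k$ be independent exponential variables of rates $2Rk$.

Discard the path if $\ell_{T_{k_1}}>k_1+\log\ve$. Discard it also as soon as
$U>Rk$ at some time in $[T_k,T_{k-1}]$. Let $g_k$ be the density of
$(T_k,\eta_{T_k})$ on the paths kept up to time $T_k$.

Then $g_{k_1}\le e^{k_1}$, so that $\|g_{k_1}\|^2\le e^{k_1}$. On a path
which is kept during a step of length $r$ we have $\int U\le\lambda r$, where
$\lambda=Rk$. Hence $g_{k-1}\le2\mc Rg_k$. By \eqref{nash},
$\|g_{k_0}\|^2\le e^{k_0}$.

Few paths are discarded. We have $T_{k_1}\ge t_N-R^{-1}\log N$. By
Proposition \ref{clt}(a) with $\gamma'=0.999\gamma$, the first rule is
applied with probability $o(1)$.

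If $k_0$ is large, Kolmogorov's inequality shows that, with probability at
least $1-\ve$, all the $T_k$ are within $2\ve$ of their means. Then
\[
[T_k,T_{k-1}]\subset[\,t^*-(2R)^{-1}\log(k/k_0)-1,\;t^*+1\,]\;.
\]
By Proposition \ref{clt}(b), outside a further event of probability $\ve$ we
have $|Z^J|^2\le Lk/k_0$ on this interval for all $k$. The constant $L$ does
not depend on $k_0$. If $k_0\ge KL/R$, the second rule is then never applied.
Thus $\|g_{k_0}\|_1\ge1-3\ve$.

\smallskip\noindent\emph{Step 3: regularization.} Apply Proposition
\ref{res}(b) to $g_{k_0}$, with accuracy $\ve e^{-k_0/2}$, with new values of
$J$ and $K$, and with a large fixed $\lambda$. By Proposition \ref{clt}(b),
for $\lambda$ large the function $v=\mc Rg_{k_0}$ has mass at least $1-5\ve$.

Let $p$ be the density of $T_{k_0}$ plus an exponential time of rate
$\lambda$. Then $v_t\le p(t)f_t$. For $\lambda$ large, $p$ gives mass at
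least $3/4$ to $S=[t^*-4\ve,t^*+4\ve]$. We obtain
\[
\int_S\|p(t)f_t-G_t(Z^{J'})\|_{L^1(\nu)}\,dt\le7\ve\;,\qquad
\int|G_t|^2\,dt\le C'e^{k_0}\;.
\]
By Markov's inequality under $p(t)\,dt$, there is $t\in S$ with $p(t)\ge1/10$
at which the two integrands are at most $70\ve\,p(t)$ and $10C'e^{k_0}p(t)$
respectively. Take $G_N=G_t/p(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ness}]
By Lemma \ref{hydro} we may take $\mu^N=\mu^N_{ss}$ and $\rho_0=\bar\rho$,
for which $\mc A=0$. The first assertion is Proposition \ref{clt}(c).

Under $\nu$, the vector $Z^J$ converges to $\mf n_J$, together with all its
moments. Apply Proposition \ref{reg}, take any $J\ge J'$, and pass to a
subsequence along which $G_N\to G$. Testing against bounded continuous
functions of $Z^J$ gives
\begin{equation}\label{test}
\|G-d\mf s_J/d\mf n_J\|_{L^1(\mf n_J)}\le\ve\;.
\end{equation}
For $M$ large, the upper limit of the norm in the theorem is therefore at
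most $3\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Denote the right side by $F(s)$. Let $\mf s_{J,s}$ be the limit law in
Proposition \ref{clt}(c). The formula for the distance between translates of
a Gaussian measure gives
\[
\|\mf s_{J,s}-\mf s_J\|_{TV}\uparrow F(s)\qquad\text{as }J\uparrow\infty\;.
\]
Total variation decreases under projection and is lower semicontinuous under
weak convergence. This gives the lower bound.

For the upper bound, apply Proposition \ref{reg} to $\mu^N$ and to
$\mu^N_{ss}$, with a common $J$. Along a subsequence, $s_N\to s'\in[s-\ve,s]$
and the two polynomials converge, say to $G'$ and $G$. As in \eqref{test},
$G'$ is within $\ve$ of $d\mf s_{J,s'}/d\mf n_J$ in $L^1(\mf n_J)$. The
distance to stationarity decreases in time, so along this subsequence
\[
\limsup\|\mu^NP_{t_N+s}-\mu^N_{ss}\|_{TV}
\le\tfrac12\|G'-G\|_{L^1(\mf n_J)}+\ve\le F(s-\ve)+2\ve\;.
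\]
Let $\ve\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cutoff}]
All the arguments above apply along subsequences, and every sequence of
configurations has a subsequence associated to a profile. By Lemma
\ref{hydro}, $|\mc A(\rho_0)|\le\mc A_*$, with equality for the full or the
empty configuration. The worst distance at time $t_N+s$ thus converges to
$\erf(\mc A_*e^{-\gamma s}/\sqrt8\sigma)$.
\end{proof}

\section{Entropy estimates}\label{s5}

In this section we prove Proposition \ref{static}. Write $\mu=f\nu$ and
$f=u^2$. We use three tools.

\smallskip\noindent\emph{Gradients of norms.} For every function $F$ and
every bond,
\begin{equation}\label{HO}
\big|\,\|\partial_xF\|-\|\partial_yF\|\,\big|
\le\|\nabla_bF\|+CN^{-1}\|\partial_xF\|\;.
\end{equation}
This is a lattice form of the inequality of \cite{HO}. It is clear for
boundary bonds. Otherwise write
$F=F_0+F_1\omega_x+F_2\omega_y+F_3\omega_x\omega_y$, with coefficients
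independent of $\eta(x)$, $\eta(y)$. Then
\begin{gather*}
\|\partial_xF\|^2=\|F_1\|^2+\chi_y\|F_3\|^2\;,\qquad
\|\partial_yF\|^2=\|F_2\|^2+\chi_x\|F_3\|^2\;,\\
\nabla_bF=F_2-F_1-(\rho_x-\rho_y)F_3\;,
\end{gather*}
and \eqref{HO} follows from the triangle inequality.

Iterate \eqref{HO} along a segment from $x$ to the boundary. For a boundary
layer $B$ of bounded width we get
\begin{equation}\label{glauber}
\sum_x\|\partial_xF\|^2\le C\mc D(F)\;,\qquad
\sum_{x\in B}\|\partial_xF\|^2\le CN^{-2}\mc D(F)\;.
\end{equation}

\smallskip\noindent\emph{Flows.} For $z\in\Lambda_N$ there is a unit flow
$\theta_z$ from $z$ to the plane $x_1=N$ with the following properties. It
starts with the bond $(z,z+e_1)$, it then stays in $\{x_1>z_1\}$, and
$|\theta_z(b)|\le C(1+|b-z|)^{1-d}$. To construct it, average lattice paths
which follow rays of uniformly distributed direction in a narrow cone around
$e_1$. If $r$ vanishes outside $\Lambda_N$, then
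\begin{equation}\label{flow}
r_z=\sum_b\theta_z(b)(r_x-r_y)\;,\qquad\text{and}\qquad
\sum_b\theta_z(b)^2\le C\mf g\;.
\end{equation}

\smallskip\noindent\emph{Quadratic forms.} Let $X$ be a random vector such
that $\nu(e^{p\cdot X})\le e^{\kappa|p|^2}$ for all $p$. For every matrix $M$,
\begin{equation}\label{HS}
\mu(|MX|^2)\le C\kappa\,\big\{\|M\|_{HS}^2+\|M\|^2H(\mu)\big\}\;.
\end{equation}
Indeed, assume $\kappa=\|M\|=1$ and let $\Gamma$ be a standard Gaussian
vector. Then
\[
\nu\big(e^{|MX|^2/16}\big)=E\,\nu\big(e^{\Gamma\cdot MX/\sqrt8}\big)
\le E\,e^{|M^*\Gamma|^2/8}\le e^{C\|M\|_{HS}^2}\;,
\]
and we conclude by the entropy inequality.

\begin{proof}[Proof of Proposition \ref{static}(a),(b)]
Part (a) follows from the logarithmic Sobolev inequality for product
measures, $H(\mu)\le C\sum_x\|\partial_xu\|^2$, and from \eqref{glauber}.

Part (b) adapts the argument of \cite{JM}. Since
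$|\mu(\omega_x)|\le C\|\partial_xu\|$, \eqref{glauber} bounds the
contribution of the singletons by $CN^{d/2-1}I(\mu)^{1/2}$.

In each set with $|A|\ge2$, select a site $z$ with maximal first coordinate.
The other terms of $\mc V$ then take the form $\sum_zX_z\xi_z$. Here $X_z$ is
bounded, local and centered, and depends only on sites $x\neq z$ with
$x_1\le z_1$. By \eqref{flow},
\[
\sum_zX_z\xi_z=\sum_bF_b\,(\xi_x-\xi_y)\;,\qquad
F_b=\sum_z\theta_z(b)X_z\;,
\]
and $F_b$ does not depend on $\eta(x)$, $\eta(y)$. Integration by parts gives
\begin{align*}
|\mu(F_b[\xi_y-\xi_x])|
&=\big|\nu(F_b\nabla_bf)+(\rho_x-\rho_y)\,\nu(F_b\partial_x\partial_yf)\big|\\
&\le C\mu(F_b^2)^{1/2}\big\{\|\nabla_bu\|+N^{-1}\|\partial_xu\|\big\}\;.
\end{align*}
By the bounded differences inequality, the vector $(X_z)$ satisfies the
hypothesis of \eqref{HS}. The matrix $\theta_z(b)$ has norm at most $CN$, by
Schur's test, and squared Hilbert--Schmidt norm at most $CN^d\mf g$. Hence
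$\sum_b\mu(F_b^2)\le CN^2\{\Theta+H(\mu)\}$. The Schwarz inequality and
\eqref{glauber} complete the proof.
\end{proof}

For (c) we start with a homogeneous measure. Let $\nabla_{x,y}u$ be the
increment of $u$ under the exchange of $\eta(x)$ and $\eta(y)$. We use the
logarithmic Sobolev inequality of Lee and Yau \cite{LY}. For the uniform
measure on the configurations of $k$ particles on $n$ sites, with $k/n$
bounded away from $0$ and $1$, it states that
\[
\Ent(u^2)\le\frac Cn\sum_{x,y}E(\nabla_{x,y}u)^2\;.
\]

\begin{lemma}\label{homog}
Consider $n$ independent Bernoulli variables, with a common density $\rho$ in
a compact subset of $(0,1)$. Let $Y=n^{-1/2}\sum_x[\eta(x)-\rho]$. For every
$\delta>0$,
\[
\Ent(u^2)\le\frac Cn\sum_{x,y}E(\nabla_{x,y}u)^2
+\delta\sum_xE(\partial_xu)^2+CE(Y^2u^2)+C_\delta E(u^2)\;.
\]
\end{lemma}

\begin{proof}
Assume $Eu^2=1$, and let $\mc G=\sum_xE(\partial_xu)^2$. Let $b_k$ and $p_k$
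be the probabilities of having $k$ particles, under the Bernoulli measure and
under $u^2$ respectively. The entropy is $\sum_kp_k\log(p_k/b_k)$ plus the
mean conditional entropy given $k$.

Call $k$ central if $|k/n-\rho|\le\chi(\rho)/2$. A noncentral value
contributes at most $Cnp_k\le CY^2p_k$ to the two terms. For central values
we bound the conditional entropy by the Lee--Yau inequality, and we use
Stirling's bound $b_k\ge cn^{-1/2}e^{-CY^2}$. It remains to estimate
$\sum_kp_k\log(\sqrt n\,p_k)$ over central $k$.

Let $F$ be the indicator of having more than $k$ particles. Sum the identity
$E(\xi_xu^2F)=E\,\partial_x(u^2F)$ over $x$. This gives
\[
\frac{n-k}{1-\rho}\,p_k
\le E\Big(u^2\Big|\sum_x\xi_x\Big|\Big)+\sum_xE|\partial_xu^2|
\le C\sqrt n\,\big\{E(|Y|u^2)+\mc G^{1/2}\big\}\;.
\]
The sum to be estimated is thus at most
$\log(1+CE(|Y|u^2)+C\mc G^{1/2})$, which is bounded by
$\delta\mc G+E(Y^2u^2)+C_\delta$.
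\end{proof}

\begin{proof}[Proof of Proposition \ref{static}(c)]
Divide $\Lambda_N$ into $m^d$ boxes $Q$ whose sides are close to $N/m$. Let
$\rho_Q$ be the value of $\rho_x$ at some point of $Q$.

We generate $\nu$ as follows. Each site is independently \emph{marked} with
probability $\epsilon=C_1/m$. An unmarked site of $Q$ is occupied with
probability $\rho_Q$. A marked site is occupied with probability
$\rho_Q+(\rho_x-\rho_Q)/\epsilon$, which lies in $[0,1]$ if $C_1$ is large.
Extend $\mu$ to this space by keeping the density $f(\eta)$.

Let $\mc F$ be the $\sigma$-algebra generated by the marks and by the
occupation of the marked sites. Let $Q'$ be the set of unmarked sites of $Q$.
Given $\mc F$, the measure is a product of homogeneous measures on the sets
$Q'$. Therefore
\begin{equation}\label{chain}
H(\mu)\le\Ent\big(E[f|\mc F]\big)+\sum_QE\big[\Ent_{Q'}f\big]\;.
\end{equation}

Given $\eta$, the sites are marked independently, with probabilities at most
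$C\epsilon$. The information in $\mc F$ can thus be produced by first
revealing $\eta$ on an independent random set of density $C\epsilon$, and
then discarding part of what was revealed. By data processing and Shearer's
inequality, the first term in \eqref{chain} is at most $C\epsilon H(\mu)$.

For large $m$, the event $|Q'|<|Q|/2$ has probability at most $e^{-c|Q|}$
under $\mu$. Since $\Ent_{Q'}f\le C|Q|E_{Q'}f$, its contribution is bounded.
On the complement we apply Lemma \ref{homog}, with $\delta=1/m$.

Write a long exchange as a succession of nearest neighbor exchanges. Along
the way the weight of the configuration changes by a bounded factor, because
the total variation of $\rho$ is bounded. The usual path counting gives
\[
\sum_Q|Q|^{-1}\sum_{x,y\in Q}\|\nabla_{x,y}u\|^2\le Cm^{-2}I(\mu)\;.
\]
Together with \eqref{glauber}, we obtain
\[
H(\mu)\le\frac Cm\{H(\mu)+I(\mu)\}+C\sum_Q\mu(\hat Y_Q^2)+C_m\;,\qquad
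\hat Y_Q=|Q|^{-1/2}\sum_{x\in Q'}[\eta(x)-\rho_Q]\;.
\]

The variables $1_{\{x\in Q'\}}[\eta(x)-\rho_Q]-\omega_x$ are independent,
centered and bounded by $2$, and have variance $O(1/m)$. Their
log-Laplace transforms are at most
$\min\{Cp^2e^{2|p|}/m,\,2|p|\}\le\kappa_mp^2$, where $\kappa_m\to0$. By
\eqref{HS}, we may replace $\hat Y_Q$ by $|Q|^{-1/2}\sum_{x\in Q}\omega_x$, at
the cost of a factor $2$ and of a term $C\kappa_mH(\mu)+C_m$.

Finally, approximate the normalized indicator of each box in $L^2$ by a
linear combination of $\varphi_1,\dots,\varphi_J$. For $J$ large, \eqref{HS}
bounds the total error by $m^{-1}H(\mu)+1$. Choosing $m$ large proves (c).
\end{proof}

\section{The resolvent equation}\label{s6}

In this section we prove Proposition \ref{res}. Let
$n_0=N^{(d-2)_++0.02}$.

\medskip\noindent{\bf Free bosons.} Let $\zeta_x$, $x\in\Lambda_N$, be
independent centered Gaussian variables with variances $\chi_x$. Their $L^2$
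space has an orthogonal basis of Wick monomials, indexed by multisets. Let
$\Pi$ be the projection on the polynomials of degree at most $n_0$. Put
\[
\dd_x=\partial/\partial\zeta_x\;,\qquad\dd_b=\dd_y-\dd_x\;,\qquad
X_x=\zeta_x-\chi_x\dd_x=\chi_x\dd_x^*\;,
\]
with $\dd_x=0$ outside $\Lambda_N$. The symbols $\dd_B$ and $\partial_B$
denote products over $B$.

Let $P$ map $\prod_{x\in A}\zeta_x$ to $\omega_A$, and map the Wick monomials
with a repeated site to $0$. Then $P^*$ is an isometry. If $E_x$ denotes the
expectation over $\eta(x)$,
\begin{equation}\label{rules}
\begin{gathered}
\partial_xP=E_xP\dd_x\;,\qquad PX_x=\omega_xE_xP\;,\\
\nabla_bP=E_xE_yP\{\dd_b-(\rho_x-\rho_y)\dd_x\dd_y\}\;.
\end{gathered}
\end{equation}
For a multiset $B$ of bounded size, $P\dd_B$ is a bounded operator. It maps
Wick monomials to orthogonal vectors, and it annihilates those whose support
does not contain $B$.

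Let $\tilde Z^J$ and $\tilde U$ be defined as $Z^J$ and $U$, with $\zeta$ in
place of $\omega$. From \eqref{rules},
\[
\omega_xP-P\zeta_x=\omega_x\partial_x\{(1-2\rho_x)P-\chi_xP\dd_x\}\;.
\]
Sum over $x$ and test against a function. On polynomials of degree at most
$n$ we get
\begin{equation}\label{comm}
\|Z_jP-P\tilde Z_j\|\le C_jN^{-d/2}n\;.
\end{equation}
On the polynomials of degree at most $n$, in either space, multiplication by
$Z_j$ or $\tilde Z_j$ has norm at most $C_j\sqrt{n+1}$.

Define
\[
\mc S=N^2\sum_b\chi_xD(\rho_x)\,\dd_b^*\dd_b=\sum_xX_x(\ms S\dd)_x\;.
\]
Here $\ms S$ is a discrete elliptic operator with Dirichlet conditions,
self-adjoint in $\ell^2(\chi)$. The operator $\ms B=D(\rho)\Delta_N+\ms S$ is
a first order difference operator with Lipschitz coefficients. Therefore
$\ms B\ms S^{-1/2}$ and $\ms S^{-1/2}\ms B$ are bounded.

Let $\psi_j$ be orthonormal eigenvectors of $\ms S$. By the min-max principle
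the eigenvalues satisfy $s_j\asymp j^{2/d}$. The variables
$z_j=\sum_x\psi_j(x)\zeta_x$ are independent standard Gaussians. With
$\mf a_j=\partial/\partial z_j$, we have $\mc S=\sum_js_j\mf a_j^*\mf a_j$.
In particular $\mc S$ dominates a constant times the degree, and
\begin{equation}\label{bochner}
\|\mc Su\|^2=\sum_js_j^2\|\mf a_ju\|^2
+\sum_{j,k}s_js_k\|\mf a_j\mf a_ku\|^2\;.
\end{equation}
In the original variables, this yields
\begin{equation}\label{H2}
\sum_{i,x}\|(\Delta_{N,i}\dd)_xu\|^2
+N^4\sum_{b,b'}\|\dd_b\dd_{b'}u\|^2\le C\|\mc Su\|^2\;.
\end{equation}

\medskip\noindent{\bf Comparison of the generators.} By Lemma \ref{alg}, the
matrix $Q_{xy}=\nu(V\omega_x\omega_y)$ is bounded, has finite range and
vanishes on the diagonal. Let
\[
\mc M=\sum_xD(\rho_x)\,X_x(\Delta_N\dd)_x
+\frac12\sum_{x,y}Q_{xy}\,\dd_x\dd_y\;.
\]

\begin{lemma}\label{cons}
Uniformly over $u=\Pi u$ with $\|\mc Su\|\le1$, and over $v$ with
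$\|v\|^2+\mc D(v)/n_1\le1$,
\[
\<v,\mc LPu\>=\<P^*v,\mc Mu\>+o(1)\;.
\]
\end{lemma}

\begin{proof}
By \eqref{glauber}, $\mc D(v)$ is comparable to
\[
N^2\sum_b\|E_xE_y(\partial_y-\partial_x)v\|^2+\sum_x\|\partial_xv\|^2\;,
\]
which is additive over degrees. We may thus assume that $v$ has degree at
most $2n_0$.

For a family indexed by bonds or sites, we write $F_b=O(\kappa)$ if
$\sum_b\|F_b\|^2\le C\kappa^2$. The letter $z$ stands for a site within
bounded distance of $b$ or $x$.

\smallskip\noindent\emph{Step 1: contact estimates.} Let $\varpi(x)=1$ and
$n_*=n_0$ if $d\le2$. Let $\varpi(x)=(1+|x|)^{-1/2}$ and $n_*=n_0^{5/6}$ if
$d=3$. Then
\begin{equation}\label{weights}
\sum_b\frac{\theta_z(b)^2}{\varpi(b-z)}\le C\mf g\;,\qquad
\sum_{x\in A}\varpi(b-x)\le Cn_*\quad\text{if }|A|\le2n_0\;.
\end{equation}
Put $\delta=N^{-1}n_1^{1/2}$ and $\delta'=(\mf gn_*)^{1/2}\delta$. In all
three dimensions $\delta'\to0$. For $d=3$, $\delta'=N^{-0.07}$. We claim that
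\begin{equation}\label{vest}
\partial_xv=O(N\delta)\;,\qquad\nabla_bv=O(\delta)\;,\qquad
\partial_z\partial_xv=O(\delta')\;.
\end{equation}
The first two bounds are clear. For the third, denote the two sites by $z$
and $z'$, with $z_1\ge z'_1$. The flow $\theta_z$ then avoids $z'$. Apply
\eqref{flow} to $r_x=\|\partial_x\partial_{z'}v\|$, and use \eqref{HO} and
\eqref{weights}. This gives
\[
\|\partial_z\partial_{z'}v\|^2\le C\mf g\sum_b\varpi(b-z')
\big\{\|\partial_{z'}\nabla_bv\|^2
+N^{-2}\|\partial_{z'}\partial_xv\|^2\big\}\;.
\]
Now sum over $z'$, using the second bound in \eqref{weights}.

For $u$, we use \eqref{H2}, the identity $\dd_z=-\sum_b\theta_z(b)\dd_b$ and
the Poincar\'e inequality. They give
\begin{equation}\label{uest}
\dd_b\dd_bu=O(N^{-2})\;,\quad
\dd_z\dd_bu=O(\mf g^{1/2}N^{-2})\;,\quad
\dd_z\dd_xu=O(\mf g^{1/2}N^{-1})\;.
\end{equation}
Let $A$ be a fixed set with $|A|\ge3$. Express two of the derivatives in
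$\dd_{x+A}$ through flows, and call $x+A'$ the nonempty set of the remaining
sites. By \eqref{weights} and \eqref{H2},
\begin{equation}\label{triple}
\sum_x\|P\dd_{x+A}u\|^2
\le C\mf g^2\sum_{b,b',x}\varpi(b-x)\|P\dd_{x+A'}\dd_b\dd_{b'}u\|^2
\le C\mf g^2n_*N^{-4}=o(N^{-d})\;.
\end{equation}

\smallskip\noindent\emph{Step 2: terms which only annihilate.} For a function
$\phi$, put
\[
\phi[\partial]=\sum_B\nu(\phi\,\omega_B)\,\partial_B\;,\qquad
\phi[\dd]=\sum_B\nu(\phi\,\omega_B)\,\dd_B\;,\qquad
\phi^\circ=\phi-\nu(\phi)\;.
\]
Let $E_b$ be the expectation over the variables on which $j_b$ depends. Put
$v_b=v-E_bv$ and $k_b=P\dd_bu$. We have
$\|(1-E_b)F\|\le C\sum_z\|\partial_zF\|$. Hence
\[
v_b=O(N\delta)\;,\qquad(1-E_b)k_b=O(\mf g^{1/2}N^{-2})\;.
\]
Expanding $Pu$ in the variables on which $j_b$ depends gives
$E_b[N^2j_b\nabla_bPu]=E_bPV_b[\dd]u$. Therefore
\begin{equation}\label{split}
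\<v,\mc LPu\>=\<v,PV[\dd]u\>-\sum_b\<v_b,PV_b[\dd]u\>
+N^2\sum_b\<v_b,j_b\nabla_bPu\>\;.
\end{equation}
By Lemma \ref{alg} and \eqref{triple}, the first term equals
$\frac12\sum Q_{xy}\<P^*v,\dd_x\dd_yu\>+o(1)$.

By \eqref{Vb},
\[
V_b[\dd]=N^2(\rho_x-\rho_y)\,c_b[\dd]\,
\{\dd_b-(\rho_x-\rho_y)\dd_x\dd_y\}\;.
\]
By \eqref{uest}, $(1-E_b)PV_b[\dd]u=O(\mf g^{1/2}N^{-1})$. Since $E_bv_b=0$,
the second term in \eqref{split} is bounded by $C\mf g^{1/2}\delta$, which
tends to $0$.

\smallskip\noindent\emph{Step 3: decoupling.} By \eqref{rules} and
\eqref{uest}, $\nabla_bPu=E_bk_b+r_b$. Here $r_b=O(\mf g^{1/2}N^{-2})$, and
$r_b$ does not depend on $\eta(x)$, $\eta(y)$. Moreover
\[
E_xE_y\big([\eta(x)-\eta(y)]v_b\big)
=(\rho_x-\rho_y)E_xE_yv_b+E_xE_y(\chi_x\partial_x-\chi_y\partial_y)v
=O(\delta)\;.
\]
So $r_b$ contributes at most $C\mf g^{1/2}\delta$ to the last term of
\eqref{split}. The rest of that term equals
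$N^2\sum_b\<j_b^\circ[\partial]v,E_bk_b\>$.

We next remove $E_b$. We have
\begin{align*}
j_b^\circ[\partial]v
&=c_b[\partial](\chi_x\partial_x-\chi_y\partial_y)v
+(\rho_x-\rho_y)\,c_b^\circ[\partial]v\\
&=-\chi_x(\omega_x-\omega_y)\,\phi_b+O(\delta)\;,
\end{align*}
where $\phi_b=c_b[\partial]\partial_x\partial_yv=O(\delta')$ does not depend
on $\eta(x)$, $\eta(y)$. Paired with $N^2(1-E_b)k_b$, the term $O(\delta)$
contributes at most $C\mf g^{1/2}\delta$. For the other term,
\[
\<(\omega_x-\omega_y)\phi_b,(1-E_b)k_b\>
=\<\phi_b,P(\chi_x\dd_x-\chi_y\dd_y)\dd_bu\>\;.
\]
By \eqref{uest}, the second factor is $O(N^{-2})$, so the contribution is at
most $C\delta'$. The last term of \eqref{split} therefore equals
$N^2\sum_b\<j_b^\circ[\partial]v,k_b\>+o(1)$.

\smallskip\noindent\emph{Step 4: the gradient condition.} Use \eqref{grad}
and sum by parts. There is no boundary term, because $h_{1,x}^\circ=0$ on the
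planes $x_1=0$, $x_1=N$. We get
\[
N^2\sum_b\<j_b^\circ[\partial]v,k_b\>
=\sum_{i,x}\<h_{i,x}^\circ[\partial]v,\,P(\Delta_{N,i}\dd)_xu\>\;.
\]
By \eqref{vest}, the terms of degree at least two in $h^\circ_{i,x}$ give
$O(\delta')$. Also $\partial_zv-\partial_xv=O(\delta')$, including for sites
$z$ outside $\Lambda_N$. Hence
\begin{equation}\label{hlin}
h_{i,x}^\circ[\partial]v=\chi_xD(\rho_x)\,\partial_xv+O(\delta')\;.
\end{equation}
By \eqref{rules}, $\chi_x\<\partial_xv,PF\>=\<P^*v,X_xF\>$. Together with
\eqref{H2}, this produces the first part of $\mc M$.
\end{proof}

The difference between $\mc M$ and $-\mc S$ is not small. On the low modes,
however, it is a first order differential operator, and the potential $U$
will control it. Let
\[
\mc E_J(u)=\sum_ks_k\big\||\tilde Z^J|\,\mf a_ku\big\|^2\;.
\]

\begin{lemma}\label{pert}
For every $\ve>0$ there are $J$, $C$ such that, for large $N$,
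\[
\|(\mc M+\mc S)u\|\le\ve\|\mc Su\|+C\<u,\mc Su\>^{1/2}+C\mc E_J(u)^{1/2}\;.
\]
\end{lemma}

\begin{proof}
In the basis $\psi_j$,
\[
\mc M+\mc S=\sum_{j,k}\ms B_{jk}\,\mf a_j^*\mf a_k
+\frac12\sum_{j,k}Q_{jk}\,\mf a_j\mf a_k\;.
\]
Let $F_j=\sum_x\psi_j(x)\omega_x$. Then $Q_{jk}=\nu(\mc L(F_jF_k))$. This is
the sum of $\nu(F_j\mc LF_k)$, of $\nu(F_k\mc LF_j)$ and of the mean of the
carr\'e du champ.

Fix $j$ and $k$. By \eqref{lin}, and by the computation which gave
\eqref{hlin}, the first two terms are $(\ms B-\ms S)_{jk}+o(1)$ and
$(\ms B-\ms S)_{kj}+o(1)$. The third is $2\ms S_{jk}+o(1)$. Thus
\begin{equation}\label{fdr}
Q_{jk}=\ms B_{jk}+\ms B_{kj}+o(1)\;.
\end{equation}

Let $\pi$ project on $\psi_1,\dots,\psi_m$, and put
$\ms T=\ms B-\pi\ms B\pi$. Since $z_j=\mf a_j+\mf a_j^*$,
\[
\mc M+\mc S=\sum_{j,k\le m}\ms B_{jk}\,z_j\mf a_k
+\sum_{j,k}\ms T_{jk}\,\mf a_j^*\mf a_k
+\frac12\sum_{j,k}Q'_{jk}\,\mf a_j\mf a_k\;.
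\]
Here $Q'_{jk}=o(1)$ if $j,k\le m$, by \eqref{fdr}, and $Q'_{jk}=Q_{jk}$
otherwise. We estimate the three sums in reverse order.

Since $Q$ is a bounded operator, $\sum_kQ_{jk}^2\le C$ for each $j$. By the
Schwarz inequality,
\[
\sum_{j,k}\frac{(Q'_{jk})^2}{s_js_k}
\le o(1)+C\Big(\sum_{j>m}s_j^{-2}\Big)^{1/2}\Big(\sum_ks_k^{-2}\Big)^{1/2}\;.
\]
This is small for large $m$, because $d\le3$. By \eqref{bochner}, the third
sum applied to $u$ has norm at most $(\ve/4)\|\mc Su\|$.

For the second sum, the commutation relations and \eqref{bochner} give
\begin{align*}
\Big\|\sum\ms T_{jk}\mf a_j^*\mf a_ku\Big\|^2
&=\sum_j\Big\|\sum_k\ms T_{jk}\mf a_ku\Big\|^2
+\sum\ms T_{jk}\ms T_{j'k'}\<\mf a_{j'}\mf a_ku,\mf a_j\mf a_{k'}u\>\\
&\le C\<u,\mc Su\>+\|\ms S^{-1/2}\ms T\ms S^{-1/2}\|^2\,\|\mc Su\|^2\;.
\end{align*}
The last operator norm is at most $Cs_m^{-1/2}$. We now fix $m$ large.

The vectors $\psi_1,\dots,\psi_m$ are bounded in the discrete $H^1$ norm,
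hence precompact in $L^2$. Given $\delta>0$, we can therefore find $J$ such
that, for large $N$ and $j\le m$,
\begin{equation}\label{approx}
z_j=\sum_{i\le J}c_{ji}\tilde Z_i+z_j'\;.
\end{equation}
Here the $c_{ji}$ are bounded uniformly in $N$, and $z_j'$ is linear in
$\zeta$ with $\|z'_j\|\le\delta$. Since
$\|z_j'\mf a_ku\|\le C\delta\|\mc Su\|$, the first sum applied to $u$ has
norm at most $C_m\delta\|\mc Su\|+C\mc E_J(u)^{1/2}$. Choose $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res}]
Norms and quadratic forms now include an integration in time. Let
$v=\mc Rg$ and $\mf N=\|v\|+\|g\|$. Take $J\ge J_0$ and $K\ge K_0$.

Multiply the equation for $v$ by $v$, and use \eqref{energy} and \eqref{two}.
The potential $U$ absorbs the term in $|Z^{J_0}|^2$. We obtain
\begin{equation}\label{apriori}
\mc D(v)\le C(\lambda+\Theta)\mf N^2\le Cn_1\mf N^2\;.
\end{equation}
By \eqref{glauber}, it follows that
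$\|(1-\Pi)P^*v\|^2\le C(n_1/n_0)\mf N^2=o(\mf N^2)$.

On the range of $\Pi$, consider
\[
\mc H=\Pi(\mc S+\tilde U)\Pi\;,\qquad\mc T=\lambda-\partial_t+\mc H\;.
\]
Since $\mc H$ is nonnegative and self-adjoint, $\mc T$ is invertible, and
$\|\mc Tu\|^2=\|\partial_tu\|^2+\|(\lambda+\mc H)u\|^2$. By the Leibniz rule
and the bound $\sum_ks_k|\mf a_k\tilde Z^J|^2\le C_J$,
\[
\<\mc Su,\tilde Uu\>\ge\frac K2\,\mc E_J(u)-C_JK\|u\|^2\;.
\]
As $\mc S$ commutes with $\Pi$, we conclude that for $\lambda$ large
\begin{equation}\label{maxreg}
\|\mc Su\|^2+\frac{\lambda^2}2\|u\|^2+K\mc E_J(u)\le\|\mc Tu\|^2\;.
\end{equation}

Let $u=\Pi u$ satisfy $\|\mc Tu\|=1$. By \eqref{maxreg},
$\<u,\mc Su\>\le2/\lambda$ and $\mc E_J(u)\le1/K$. Apply Lemma \ref{pert} and
choose $J$, $K$, $\lambda_0$ large, in this order. Then
$\|(\mc M+\mc S)u\|\le\ve/8$.

By \eqref{comm},
\[
\|(UP-P\tilde U)u\|\le C_JKN^{-d/2}n_0\,(\|u\|+\|\mc Su\|)=o(1)\;.
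\]
Also $\|\tilde Uu\|\le C_JK(\|u\|+\|\mc Su\|)$ is bounded.

Now test the equation for $v$ against $Pu$. Apply Lemma \ref{cons} at each
time, in its homogeneous form, and use \eqref{apriori}. This gives
\begin{align*}
\lambda\<P^*g,u\>&=\<v,(\lambda-\partial_t+U-\mc L)Pu\>\\
&=\<P^*v,\mc Tu\>-\<P^*v,(\mc M+\mc S)u\>+o(\mf N)\;.
\end{align*}
Set $\tilde w=\lambda(\mc T^*)^{-1}\Pi P^*g$. The left side equals
$\<\tilde w,\mc Tu\>$, and $\mc Tu$ is an arbitrary unit vector in the range
of $\Pi$. Hence $\|P^*v-\tilde w\|\le\ve\mf N/4$ for large $N$.

From its definition,
\[
\|\tilde w\|\le\|g\|\;,\qquad\|\partial_t\tilde w\|\le\lambda\|g\|\;,\qquad
\<\tilde w,(\mc S+\tilde U)\tilde w\>\le\lambda\|g\|^2\;.
\]
Assuming, as we may, that $\ve\le1$, we deduce that $\mf N\le3\|g\|$. The
function $w=P\tilde w$ thus satisfies $\|v-w\|\le\ve\|g\|$. By \eqref{rules},
$\mc D(w)\le C\<\tilde w,\mc S\tilde w\>$. By \eqref{comm} and
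$n_0=o(N^{d/2})$,
\[
\<w,Uw\>\le2\<\tilde w,\tilde U\tilde w\>+o(1)\|g\|^2\;.
\]
This proves (a).

For (b), project $\tilde w_t$ on the spectral subspace
$\{\mc S\le16\lambda/\ve^2\}$. The total error is at most $\ve\|g\|/4$. The
result is a polynomial of bounded degree in a bounded number of the $z_j$,
with coefficients bounded by $C\|\tilde w_t\|$.

Use \eqref{approx}, with $\delta$ small, to replace these $z_j$ by linear
combinations of $\tilde Z_1,\dots,\tilde Z_{J'}$. This yields polynomials
$G_t$ with $|G_t|\le C\|\tilde w_t\|$ and
$\|\tilde w-G_t(\tilde Z^{J'})\|\le\ve\|g\|/2$. Finally, \eqref{comm} shows
that
\[
\|PG_t(\tilde Z^{J'})-G_t(Z^{J'})\|=o(\|g\|)\;. \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{CY} C.-C. Chang, H.-T. Yau, Fluctuations of one-dimensional
Ginzburg--Landau models in nonequilibrium, Comm. Math. Phys. 145 (1992).

\bibitem{Ch} J. P. Chen, Canonical local equilibrium and cutoff profiles for
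the symmetric exclusion process on discrete tori, arXiv:2609.10304.

\bibitem{ELS} G. Eyink, J. L. Lebowitz, H. Spohn, Lattice gas models in
contact with stochastic reservoirs: local equilibrium and relaxation to the
steady state, Comm. Math. Phys. 140 (1991).

\bibitem{FLM} J. Farfan, C. Landim, M. Mourragui, Hydrostatics and dynamical
large deviations of boundary driven gradient symmetric exclusion processes,
Stochastic Process. Appl. 121 (2011).

\bibitem{GNS} N. Gantert, E. Nestoridi, D. Schmid, Mixing times for the
simple exclusion process with open boundaries, Ann. Appl. Probab. 33 (2023).

\bibitem{GJMM} P. Gon\c calves, M. Jara, R. Marinho, O. Menezes, Sharp
convergence to equilibrium for the SSEP with reservoirs, arXiv:2110.06353.

\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani, M. G. Westdickenberg, A
two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic
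limit, Ann. Inst. H. Poincar\'e Probab. Statist. 45 (2009).

\bibitem{HKS} J. Hermon, G. Kozma, J. Salez, Universality of cutoff for the
exclusion process, arXiv:2609.31187.

\bibitem{HO} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, ``Schr\"odinger
inequalities'' and asymptotic behavior of the electron density of atoms and
molecules, Phys. Rev. A 16 (1977).

\bibitem{JM} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting
particle systems, arXiv:1810.09526.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling limits of interacting
particle systems}, Springer, 1999.

\bibitem{La} H. Lacoin, Mixing time and cutoff for the adjacent transposition
shuffle and the simple exclusion, Ann. Probab. 44 (2016); The cutoff profile
for the simple exclusion process on the circle, Ann. Probab. 44 (2016).

\bibitem{LMO} C. Landim, A. Milan\'es, S. Olla, Stationary and nonequilibrium
fluctuations in boundary driven exclusion processes, arXiv:math/0608165.

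\bibitem{LS} C. Landim, S. Sethuraman, Non-equilibrium fluctuations of
gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

\bibitem{LaY} C. Landim, H.-T. Yau, Fluctuation-dissipation equation of
asymmetric simple exclusion processes, Probab. Theory Related Fields 108
(1997).

\bibitem{LY} T.-Y. Lee, H.-T. Yau, Logarithmic Sobolev inequality for some
models of random walks, Ann. Probab. 26 (1998).

\bibitem{Sa} J. Salez, Universality of cutoff for exclusion with reservoirs,
Ann. Probab. 51 (2023).

\bibitem{Se} U. Seifert, Entropy production along a stochastic trajectory and
an integral fluctuation theorem, Phys. Rev. Lett. 95 (2005).

\bibitem{Sp} H. Spohn, Long range correlations for stochastic lattice gases
in a non-equilibrium steady state, J. Phys. A 16 (1983).

\bibitem{Tr} H.-Q. Tran, Cutoff for the non reversible SSEP with reservoirs,
Electron. J. Probab. 28 (2023).

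\bibitem{Va} J. L. V\'azquez, \emph{The porous medium equation: mathematical
theory}, Oxford University Press, 2007.

\end{thebibliography}

\end{document}
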